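# Lindenstrauss's pointwise ergodic theorem for von Neumann algebras

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the weak type (1,1) maximal inequality and the pointwise ergodic theorem along every tempered Følner sequence, for trace-preserving actions of locally compact second countable groups on semifinite von Neumann algebras. For general amenable groups, such results were known only along specially constructed subsequences. The main tool is a random covering lemma for projections. It uses Cuculescu's recursion, with a projection resembling the dilated stopping projection of noncommutative Calderón–Zygmund theory. We also treat state-preserving actions, and prove operator-valued versions of the maximal inequalities of Stein–Strömberg, Naor–Tao and Besicovitch.

## 1. Introduction

### The problem

Let $G$ be a locally compact second countable group with right Haar measure $m$. Let $\mathcal M$ be a von Neumann algebra with a normal semifinite faithful trace $\tau$. Let $\alpha$ be an action of $G$ on $\mathcal M$ by $\tau$-preserving automorphisms, with weak\* continuous orbits. It extends to a strongly continuous isometric action on $L_p(\mathcal M)$ for $1\le p<\infty$.

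For compact sets $F_n\subset G$ of positive measure, put
$$A_na=\frac1{m(F_n)}\int_{F_n}\alpha_g(a)\,dm(g).$$
The sequence $(F_n)$ is *Følner* if $m(F_ng\,\triangle\,F_n)/m(F_n)\to0$ for every $g\in G$. It is *$C$-tempered* if
$$m\Big(\bigcup_{j<n}F_nF_j^{-1}\Big)\le C\,m(F_n)\qquad\text{for all }n.$$

Lindenstrauss [Li] proved that, for actions on probability spaces, the averages along a tempered Følner sequence satisfy a weak type (1,1) maximal inequality and converge almost everywhere. His sets are our $F_n^{-1}$, since $\alpha_gf=f\circ g^{-1}$ in that case. Every amenable $G$ has such a sequence. We consider the problem of whether this theorem holds when $\mathcal M$ is noncommutative.

We use the standard terminology. A family $(T_i)$ of positive maps on $L_1(\mathcal M)$ is of *weak type (1,1) with constant $K$* if, for all $a\in L_1(\mathcal M)_+$ and $\lambda>0$, there is a projection $e\in\mathcal M$ with
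$$e\,T_i(a)\,e\le\lambda\quad\text{for all }i,\qquad \tau(1-e)\le K\|a\|_1/\lambda .$$
A sequence $(a_n)$ converges to $a$ *bilaterally almost uniformly* (b.a.u.) if, for each $\varepsilon>0$, there is a projection $e$ with $\tau(1-e)\le\varepsilon$ and $\|e(a_n-a)e\|_\infty\to0$. It converges *almost uniformly* (a.u.) if one can arrange $\|(a_n-a)e\|_\infty\to0$.

### Best previous results

For a single transformation, the theory is due to Lance [La], Yeadon [Ye], and Junge and Xu [JX]. For groups, the following results are known.

- Hong, Liao and Wang [HLW] treated ball averages under a doubling condition.
- Cadilhac and Wang [CW] proved the maximal and pointwise theorems for every amenable group, along *admissible* Følner sequences. These are subsequences adapted to a filtration built from quasi-tilings.
- Chakraborty, Xia and Zacharias [CXZ] obtained both theorems for unimodular groups, along a suitable subsequence of any two-sided Følner sequence. They also treated the nontracial case.
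- Bikram, Kundu, Hariharan G and Saha [BKHS] extended the result of [CW] to a suitable subsequence of any Reiter sequence.

Cadilhac and Wang note that admissibility is "a more restrictive and technical condition" than temperedness. They explain that Lindenstrauss's proof does not extend directly, "due to the current lack of understanding of noncommutative covering lemmas". To our knowledge, the tempered case has remained open.

### New results

We settle the tempered case, and we allow weighted averages. Let $w_n:G\to[0,\infty)$ be Borel functions with $\int w_n\,dm=1$. From now on,
$$A_na=\int_G w_n(g)\,\alpha_g(a)\,dm(g).$$
Call $(w_n)$ *$C$-tempered* if there are Borel functions $\widetilde w_n:G\to[0,\infty)$ with $\int\widetilde w_n\,dm\le C$ such that
$$w_n(hg)\le\widetilde w_n(h)\quad\text{whenever }h\in G\text{ and }w_j(g)>0\text{ for some }j<n.\tag{1}$$
Call $(w_n)$ *Reiter* if $\int|w_n(hg)-w_n(h)|\,dm(h)\to0$ for every $g\in G$.

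If $(F_n)$ is $C$-tempered, so is $w_n=\mathbf 1_{F_n}/m(F_n)$: take for $\widetilde w_n$ the indicator of $\bigcup_{j<n}F_nF_j^{-1}$ divided by $m(F_n)$. If $(F_n)$ is Følner, this sequence $(w_n)$ is Reiter.

**Theorem A (maximal inequalities).** *Let $(w_n)$ be $C$-tempered.*

1. *The sequence $(A_n)$ is of weak type (1,1) with constant $8(1+C)$.*
2. *For $1<p<\infty$ and $a\in L_p(\mathcal M)_+$, there is $b\in L_p(\mathcal M)_+$ such that $A_na\le b$ for all $n$ and*
$$\|b\|_p\le c\,(1+C)^{1/p}\frac{p^2}{(p-1)^2}\,\|a\|_p,$$
*where $c$ is an absolute constant.*

Theorem A requires neither amenability nor unimodularity.

**Theorem B (pointwise theorem).** *Let $(w_n)$ be tempered and Reiter. For example, it may come from any tempered Følner sequence. For $1\le p<\infty$ and $a\in L_p(\mathcal M)$, we have $A_na\to Pa$ b.a.u., where $P$ is the mean ergodic projection onto the $\alpha$-fixed elements. For $p\ge2$ the convergence is a.u.*

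For the failure of a.u. convergence when $p<2$, see Hong and Ricard [HR].

**Theorem C (nontracial case).** *Suppose instead that $\mathcal M$ is any von Neumann algebra and that $\alpha$ preserves a normal faithful state. Let $(w_n)$ be $C$-tempered and $1<p<\infty$. Then Theorem A(2) holds in the Haagerup space $L_p(\mathcal M)$.*

*If $(w_n)$ is also Reiter and $a\in L_p(\mathcal M)$ is self-adjoint, then there are an $\alpha$-fixed $a_0\in L_p(\mathcal M)$ and elements $b_N\in L_p(\mathcal M)_+$ with*
$$-b_N\le A_na-a_0\le b_N\quad(n\ge N),\qquad\|b_N\|_p\to0 .$$

The covering lemma also applies without a group. Let $X$ be a complete separable metric space with a Borel measure $\mu$ that is finite on bounded sets. Replace $X$ by the support of $\mu$, and write $B(x,r)$ for closed balls. For $f\in L_1(X;L_1(\mathcal M))$, put
$$M_rf(x)=\frac1{\mu(B(x,r))}\int_{B(x,r)}f\,d\mu .$$

**Theorem D (ball averages).** *Let $(\mathcal M,\tau)$ be semifinite with separable predual. The family $(M_r)_{r>0}$ is of weak type (1,1) on $L_\infty(X,\mu)\,\overline\otimes\,\mathcal M$ in each of the following cases.*

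1. *For some $d\ge2$ and $K\ge1$, one has $\mu(B(y,(1+\frac1d)r))\le K\mu(B(x,r))$ whenever $y\in B(x,r)$. The constant is then $O(K^2d\log d)$.*
2. *The measure $\mu$ is an arbitrary Radon measure on $\mathbb R^d$, and the metric comes from any norm. The constant is then at most $16\cdot25^d$.*

Operator-valued weak type bounds were known for doubling spaces [Me, HLW], with constant $O(d)$ for Euclidean balls and Lebesgue measure [Ho]. Part 1 is the operator-valued form of a theorem of Naor and Tao [NT], who showed that the order $d\log d$ is optimal in this class even for scalar functions. It contains the Stein–Strömberg bound [SS] for every norm on $\mathbb R^d$. Part 2 is the operator-valued Besicovitch maximal inequality, and needs no doubling or growth condition.

### The idea

In his proof of the weak type (1,1) bound for noncommutative singular integrals, Cadilhac [Ca, §3.1], following Parcet [Pa], starts from Cuculescu's stopping projections $p_Q$ [Cu], indexed by dyadic cubes. He then forms
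$$\zeta=\Big(\bigvee_Qp_Q\mathbf 1_{5Q}\Big)^{\perp}.$$
The projections in this join need not commute. Even so, the trace of $\zeta^\perp$ is controlled by $\sum_Q|5Q|\,\tau(p_Q)$, and $\zeta(x)p_Q=0$ holds exactly for $x\in5Q$. These two facts are what localise the singular integral.

In [Ca], $\zeta$ is built after the stopping projections. We also use Cuculescu's projections, and build a projection resembling $\zeta$ during their construction. Going from large scales to small, we compress each average by this projection, formed from the larger scales. Stopping projections attached to overlapping sets of different scales are then orthogonal, and no filtration is needed.

To control overlaps within one scale, we use Lindenstrauss's Poisson selection [Li] (see also [NT]), together with the fact that a join of projections dominates their arithmetic mean. The construction is equivariant, so no transference principle is needed either.

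## 2. Preliminaries

### Measurability

Suppose $\mathcal M$ acts on a separable Hilbert space. Call an $\mathcal M$-valued map measurable if all its matrix coefficients are measurable.

Sums and products of measurable maps are measurable. So is $\mathbf 1_{(\lambda,\infty)}(b)$ when $b$ is bounded, self-adjoint and measurable. Hence so is a countable join of measurable projections, since $\bigvee_ip_i=\mathbf 1_{(0,\infty)}(\sum_i2^{-i}p_i)$.

Integrals of $\mathcal M$-valued maps are taken weakly. The trace is a countable sum of positive vector functionals, so it commutes with integrals of positive maps. We also use the inequality $\tau(\bigvee_ip_i)\le\sum_i\tau(p_i)$.

### Poisson processes

Let $X$ be a complete separable metric space, and $\mu$ a Borel measure that is finite on bounded sets. Put $\nu=\mu\otimes dt$ on $X\times[0,\infty)$.

Let $\Omega_0$ be the space of subsets of $X\times[0,\infty)$ with finitely many points in each bounded set. Equip it with the law of the Poisson process of intensity $\nu$. The points of a configuration can be enumerated by measurable maps. See [LP] for this and the other standard facts below.

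For measurable $\phi\ge0$, Campbell's formula states that
$$\mathbb E\sum_{u\in\omega}\phi(u)=\int\phi\,d\nu .\tag{2}$$

Suppose $\nu(E)=\theta\in(0,1]$. Then $\omega\cap E$ is almost surely finite, and it is nonempty with probability $1-\exp(-\theta)\ge\theta/2$. Given their number, its points are independent with law $\nu|_E/\theta$. Therefore
$$\mathbb E\Big[\frac1{\#(\omega\cap E)}\sum_{u\in\omega\cap E}\phi(u)\Big]\ge\frac12\int_E\phi\,d\nu ,\tag{3}$$
where the mean over the empty set is $0$. This also holds trivially when $\theta=0$.

### Passing to limits

The following compactness argument goes back to Yeadon [Ye].

**Lemma 1.** *For each index $i$, let $(y_{i,N})_{N\ge1}$ be an increasing sequence in $\mathcal M_+\cap L_1(\mathcal M)$ that converges in $L_1$ to $y_i$. Suppose there are projections $e_N$ with $\tau(1-e_N)\le\beta$ and $e_Ny_{i,N}e_N\le\lambda$ for all $i,N$. Then there is a projection $e$ with $\tau(1-e)\le2\beta$ and $ey_ie\le2\lambda$ for all $i$.*

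*Proof.* Let $h$ be a weak\* cluster point of $(e_N)$. Then $0\le h\le1$, and $\tau(1-h)\le\beta$ by lower semicontinuity.

Fix $y=y_{i,L}$. For $N\ge L$ we have $\|y^{1/2}e_Ny^{1/2}\|=\|e_Nye_N\|\le\lambda$. Hence $y^{1/2}hy^{1/2}\le\lambda$.

Put $e=\mathbf 1_{[1/2,1]}(h)$. Since $1-e\le2(1-h)$, we get $\tau(1-e)\le2\beta$. Since $e\le2h$, we get $\|eye\|=\|y^{1/2}ey^{1/2}\|\le2\lambda$. Now let $L\to\infty$. ∎

## 3. A covering lemma for projections

In this section $\mathcal M$ acts on a separable Hilbert space, and $(X,\mu)$ is as above. For $1\le n\le N$, let $k_n,\widetilde k_n:X\times X\to[0,\infty)$ be Borel kernels satisfying two conditions:

- **(K1)** $\int k_n(x,y)\,d\mu(x)\le1$ for every $y$.
- **(K2)** If $j<n$ and $k_j(x,y)>0$, then $k_n(z,y)\le\widetilde k_n(z,x)$ for every $z$.

One may think of $k_n(z,\cdot)$ as the normalised indicator of a ball of scale $n$ centred at $z$. Then $\widetilde k_n(z,\cdot)$ describes an enlargement containing the centre of every smaller ball that meets it.

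Let $\Omega=\Omega_0^N$. Its points $\omega=(\omega_1,\dots,\omega_N)$ consist of $N$ independent Poisson configurations.

**Lemma 2.** *Let $\lambda>0$, and let $b_1,\dots,b_N:X\to\mathcal M_+$ be bounded measurable maps with $\tau(b_n(x))<\infty$ for all $n,x$. There are measurable projection-valued maps $e,p_1,\dots,p_N$ on $X\times\Omega$ with the following properties. Writing $h_n(x)=\mathbb E\,p_n(x,\cdot)$, we have, for all $n,x,y,\omega$:*

**(a)** $\;e(x,\omega)\,b_n(x)\,e(x,\omega)\le\lambda$;

**(b)** $\;\lambda\,\tau(h_n(x))\le\tau(h_n(x)b_n(x))$;

**(c)** $\;\displaystyle\sum_{n=1}^N\int k_n(x,y)\,h_n(x)\,d\mu(x)\le2\;$ *as an operator inequality in $\mathcal M$;*

**(d)** $\;\displaystyle\mathbb E\,\tau(1-e(x,\cdot))\le\sum_{n=1}^N\Big(\tau(h_n(x))+\int\widetilde k_n(z,x)\,\tau(h_n(z))\,d\mu(z)\Big).$

*Proof.* For $n=N,N-1,\dots,1$, in this order, define
$$\zeta_n(x,\omega)=\Big(\bigvee\big\{p_l(z,\omega):\ l>n,\ (z,t)\in\omega_l,\ t<\widetilde k_l(z,x)\big\}\Big)^\perp,\tag{4}$$
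$$p_n(x,\omega)=\mathbf 1_{(\lambda,\infty)}\big(\zeta_n(x,\omega)\,b_n(x)\,\zeta_n(x,\omega)\big).\tag{5}$$
In particular $\zeta_N=1$. By downward induction and Section 2, these maps are jointly measurable. The same induction shows that $p_n$ depends only on $x$ and $\omega_{n+1},\dots,\omega_N$. Thus **the map $p_n(\cdot,\omega)$ is independent of $\omega_n$**.

We now omit $\omega$ from the notation. Since $\lambda>0$, we have $p_n(x)\le\zeta_n(x)$. Set
$$q_n(x)=\zeta_n(x)-p_n(x),\qquad e(x)=\bigwedge_{n=1}^Nq_n(x).$$

*Proof of (a) and (b).* By (5),
$$q_n(x)b_n(x)q_n(x)\le\lambda,\qquad p_n(x)b_n(x)p_n(x)\ge\lambda p_n(x).$$
The first inequality gives (a), since $e(x)\le q_n(x)$. Taking traces and expectations in the second gives (b).

*Proof of (c).* Fix $y$. Let $E_n=\{(x,s):0\le s<k_n(x,y)\}$, so that $\nu(E_n)\le1$ by (K1). Define
$$r_n=\bigvee\{p_n(x):(x,s)\in\omega_n\cap E_n\}.$$

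We claim that $r_1,\dots,r_N$ are mutually orthogonal. Let $j<n$, and take $(x,s)\in\omega_j\cap E_j$ and $(z,t)\in\omega_n\cap E_n$. Then $k_j(x,y)>0$, so (K2) gives
$$t<k_n(z,y)\le\widetilde k_n(z,x).$$
Hence $p_n(z)$ occurs in the join (4) that defines $\zeta_j(x)$. Since $p_j(x)\le\zeta_j(x)$, it follows that $p_j(x)p_n(z)=0$. Taking joins proves the claim. Consequently
$$\sum_{n=1}^Nr_n\le1 .\tag{6}$$

The projection $r_n$ dominates each $p_n(x)$ with $(x,s)\in\omega_n\cap E_n$, so it dominates their arithmetic mean. Fix $\omega_{n+1},\dots,\omega_N$ and a vector $\xi$. Apply (3) to $\omega_n$, with $\phi(x,s)=\langle p_n(x)\xi,\xi\rangle$, and then average over the remaining configurations. Since $\xi$ is arbitrary, this gives
$$\mathbb E\,r_n\ge\frac12\int k_n(x,y)\,h_n(x)\,d\mu(x).$$
Summing over $n$ and using (6) proves (c).

*Proof of (d).* We have $1-e(x)=\bigvee_n\big(p_n(x)\vee\zeta_n(x)^\perp\big)$. By (4) and subadditivity of the trace on joins,
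$$\tau(1-e(x))\le\sum_n\tau(p_n(x))+\sum_n\ \sum_{(z,t)\in\omega_n}\mathbf 1_{\{t<\widetilde k_n(z,x)\}}\,\tau(p_n(z)).$$
Take expectations. In the $n$th term of the last sum, first fix $\omega_{n+1},\dots,\omega_N$ and apply (2) to $\omega_n$. The result is (d). ∎

## 4. Proof of Theorem A

We first prove the following finite statement.

> **(∗)** For $a\in\mathcal M_+\cap L_1(\mathcal M)$, $\lambda>0$ and $N\ge1$, there is a projection $e$ such that $e(A_na)e\le\lambda$ for $n\le N$ and $\tau(1-e)\le2(1+C)\tau(a)/\lambda$.

**Step 1: reduction to the separable case.** Assume $a\neq0$, and let $(g_i)$ be a dense sequence in $G$. Let $\mathcal M_0$ be the weak\* closure of the $*$-algebra generated by the elements $\alpha_{g_i}(a)$, with no unit adjoined.

The algebra $\mathcal M_0$ contains the whole orbit of $a$. It is therefore $\alpha$-invariant and contains every $A_na$. Its unit $u$ is the support of $a'=\sum_i2^{-i}\alpha_{g_i}(a)$. The trace is semifinite on $\mathcal M_0$, because the projections $\mathbf 1_{(1/l,\infty)}(a')$ have finite trace and increase to $u$.

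The normal positive functional $\tau(a'\,\cdot)$ is faithful on $\mathcal M_0$. Its GNS space is separable, since $\mathcal M_0$ is countably generated. If $e\in\mathcal M_0$ satisfies (∗) in $\mathcal M_0$, then $e+1-u$ satisfies (∗) in $\mathcal M$. So we may assume that $\mathcal M$ acts on a separable Hilbert space.

**Step 2: applying the covering lemma.** Take $X=G$, with a compatible metric whose closed balls are compact. Let $\mu(E)=m(E^{-1})$, which is a left Haar measure. Put
$$k_n(x,y)=w_n(x^{-1}y),\qquad\widetilde k_n(z,x)=\widetilde w_n(z^{-1}x),\qquad b_n(x)=\alpha_x(A_na).$$
Condition (K1) holds because
$$\int w_n(x^{-1}y)\,d\mu(x)=\int w_n(gy)\,dm(g)=1 .$$
Condition (K2) is (1) with $h=z^{-1}x$ and $g=x^{-1}y$. Let $p_n$, $h_n$ and $e$ be the maps constructed in Lemma 2.

**Step 3: equivariance.** Let $G$ act on $\Omega$ by sending each point $(z,t)$ of each configuration to $(gz,t)$. This action preserves the probability measure, because $\mu$ is left invariant.

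We have $\widetilde k_n(gz,gx)=\widetilde k_n(z,x)$ and $b_n(gx)=\alpha_g(b_n(x))$. Automorphisms commute with joins and with the Borel functional calculus. Downward induction in (4) and (5) therefore gives
$$p_n(gx,g\omega)=\alpha_g(p_n(x,\omega)).$$
Let $o$ be the identity of $G$, and put $H_n=h_n(o)$. Taking expectations, we obtain
$$h_n(x)=\alpha_x(H_n)\qquad(x\in G).\tag{7}$$

**Step 4: the estimate.** By (7), property (c) at $y=o$ reads
$$\sum_{n=1}^N\int w_n(g)\,\alpha_{g^{-1}}(H_n)\,dm(g)\le2 .$$
Apply the positive normal functional $\tau(\,\cdot\,a)$. Since $\tau$ is $\alpha$-invariant, we get $\sum_n\tau(H_n\,A_na)\le2\tau(a)$. Property (b) at $x=o$ now gives
$$\lambda\sum_{n=1}^N\tau(H_n)\le2\tau(a).$$

By (7), $\tau(h_n(z))=\tau(H_n)$ for every $z$. Moreover $\int\widetilde k_n(z,o)\,d\mu(z)=\int\widetilde w_n\,dm\le C$. So property (d) gives
$$\mathbb E\,\tau(1-e(o,\cdot))\le(1+C)\sum_{n=1}^N\tau(H_n)\le\frac{2(1+C)\tau(a)}\lambda .$$
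Choose $\omega$ for which $\tau(1-e(o,\omega))$ is at most its expectation. By (a), the projection $e(o,\omega)$ satisfies (∗).

**Step 5: conclusion.** Let $a\in L_1(\mathcal M)_+$ and $a_N=\min(a,N)$. Apply (∗) to $a_N$ at level $\lambda/2$. Then apply Lemma 1, with $y_{n,N}=A_na_N$ for $n\le N$, with $y_{n,N}=0$ for $n>N$, and with $\beta=4(1+C)\|a\|_1/\lambda$. This proves part 1.

Part 2 follows from the interpolation theorem of Junge and Xu [JX, Theorem 3.1], in the following form. Let $(T_n)$ be positive linear maps on $L_1(\mathcal M)+\mathcal M$ that are contractive on $\mathcal M$ and of weak type (1,1) with constant $K$. Then, for $1<p<\infty$ and $a\in L_p(\mathcal M)_+$, there is $b\in L_p(\mathcal M)_+$ with $T_na\le b$ for all $n$ and $\|b\|_p\le cK^{1/p}p^2(p-1)^{-2}\|a\|_p$. ∎

## 5. Proof of Theorem B

This is the usual density argument.

Let $P$ be the orthogonal projection of $L_2(\mathcal M)$ onto the fixed vectors. Its kernel is the closed span of the elements $b-\alpha_g(b)$, with $b\in L_2(\mathcal M)\cap\mathcal M$ and $g\in G$. For $q\in\{2,\infty\}$, right invariance of $m$ and the Reiter property give
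$$\|A_n(b-\alpha_g(b))\|_q\le\|b\|_q\int|w_n(h)-w_n(hg^{-1})|\,dm(h)\longrightarrow0 .\tag{8}$$
Hence $A_n\to P$ strongly on $L_2(\mathcal M)$. By Fatou's lemma, $P$ is contractive for every $L_p$ norm on $L_1(\mathcal M)\cap\mathcal M$. It therefore extends to a contraction on $L_p(\mathcal M)$ for $1\le p<\infty$. This extension is the mean ergodic projection.

For $a\in L_p(\mathcal M)$, let $\rho(a)$ be the infimum of those $\varepsilon>0$ for which some projection $e$ satisfies
$$\tau(1-e)\le\varepsilon,\qquad\limsup_n\|e(A_na-Pa)e\|_\infty\le\varepsilon .$$
Define $\rho'(a)$ in the same way, using $\|(A_na-Pa)e\|_\infty$. Clearly $\rho\le\rho'$. Taking meets of projections shows that both are subadditive.

If $\rho(a)=0$, then $A_na\to Pa$ b.a.u.: take the meet of projections chosen for $\varepsilon2^{-j}$, $j\ge1$. Likewise, $\rho'(a)=0$ implies a.u. convergence.

**Claim.** As $\|a\|_p\to0$, we have $\rho(a)\to0$. If $p\ge2$, we also have $\rho'(a)\to0$.

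To prove this, let $a\ge0$ and $\delta>0$. Then $a\le\delta+(a-\delta)_+$ and $\|(a-\delta)_+\|_1\le\delta^{1-p}\|a\|_p^p$. Theorem A gives a projection $e$ with
$$\sup_n\|e(A_na)e\|_\infty\le2\delta,\qquad\tau(1-e)\le8(1+C)\delta^{-p}\|a\|_p^p .\tag{9}$$
A general $a$ is a linear combination of four positive elements of norm at most $\|a\|_p$. The single operator $Pa$ is controlled by the projection $\mathbf 1_{[0,\delta]}(|Pa|)$, whose complement has trace at most $\delta^{-p}\|a\|_p^p$. This proves the claim for $\rho$.

For $p\ge2$ we have
$$A_n(|a|^2)-|A_na|^2=\int w_n(g)\,|\alpha_g(a)-A_na|^2\,dm(g)\ge0 .$$
Thus $\|(A_na)e\|_\infty^2\le\|eA_n(|a|^2)e\|_\infty$ for every projection $e$. Applying (9) to $|a|^2\in L_{p/2}(\mathcal M)$ proves the claim for $\rho'$.

By (8), $\rho'$ vanishes on a dense subspace of $L_2(\mathcal M)$. By the claim and subadditivity, it vanishes on all of $L_2(\mathcal M)$. In particular, both $\rho$ and $\rho'$ vanish on $L_1(\mathcal M)\cap\mathcal M$, which is dense in every $L_p(\mathcal M)$ with $p<\infty$. A second use of the claim shows that $\rho=0$ on $L_p(\mathcal M)$ for $1\le p<\infty$, and that $\rho'=0$ there for $2\le p<\infty$. ∎

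## 6. Proof of Theorem C

We use Haagerup's reduction method, as in [JX, §7] and [HJX].

Let $\varphi$ be the invariant state, $\sigma$ its modular group, and $D\in L_1(\mathcal M)$ its density. The action on $L_p(\mathcal M)$ is the positive isometric extension of
$$D^{1/2p}xD^{1/2p}\mapsto D^{1/2p}\alpha_g(x)D^{1/2p}\qquad(x\in\mathcal M).$$

Let $\Gamma=\mathbb Z[1/2]$, viewed as a discrete group. Let $\mathcal R=\mathcal M\rtimes_\sigma\Gamma$, with dual state $\widehat\varphi$ and canonical conditional expectation $\Phi:\mathcal R\to\mathcal M$. We use the following facts from [HJX, Theorem 2.1 and its proof, and §3].

- There are bounded self-adjoint elements $v_k$ in the group von Neumann algebra of $\Gamma$ such that the centralisers $\mathcal R_k$ of $\varphi_k=\widehat\varphi(\exp(-v_k)\,\cdot)$ increase and have weak\* dense union. Moreover $v_k\in\mathcal R_k$.
- There are $\widehat\varphi$-preserving normal conditional expectations $\Phi_k:\mathcal R\to\mathcal R_k$.
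- The maps $\Phi$ and $\Phi_k$ extend to positive contractive projections of $L_p(\mathcal R)$ onto $L_p(\mathcal M)$ and $L_p(\mathcal R_k)$, respectively. For every $a\in L_p(\mathcal R)$, we have $\Phi_ka\to a$ in norm.

**The maximal inequality.** Since $\alpha$ preserves $\varphi$, it commutes with $\sigma$. It therefore extends to a weak\* continuous action on $\mathcal R$ that preserves $\widehat\varphi$ and fixes the group algebra of $\Gamma$ pointwise. The extension fixes $v_k$. Hence it preserves $\mathcal R_k$ and the finite trace $\tau_k=\varphi_k|_{\mathcal R_k}$.

The density of $\widehat\varphi|_{\mathcal R_k}$ with respect to $\tau_k$ is the fixed element $\exp(v_k)$. So the canonical isometric order isomorphism from the Haagerup space $L_p(\mathcal R_k)$ onto $L_p(\mathcal R_k,\tau_k)$ intertwines the actions.

Let $a\in L_p(\mathcal M)_+$, and let $K_p$ be the constant in Theorem A(2). That theorem gives $c_k\in L_p(\mathcal R_k)_+$ with $A_n\Phi_ka\le c_k$ for all $n$ and $\|c_k\|_p\le K_p\|a\|_p$. Let $c_\infty$ be a weak cluster point of $(c_k)$. The positive cone is weakly closed, so $A_na\le c_\infty$ for all $n$. Then $b=\Phi c_\infty$ is the required majorant.

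**Convergence.** For self-adjoint $v\in L_p(\mathcal M)$, put
$$\gamma(v)=\lim_{N\to\infty}\ \inf\{\|b\|_p:\ -b\le A_nv\le b\text{ for all }n\ge N\}.$$
This is a seminorm. The maximal inequality applied to $|v|$ shows that all these infima are finite and that $\gamma(v)\le K_p\|v\|_p$.

The case $q=\infty$ of (8) holds for all elements of $\mathcal M$. Hence $\gamma$ vanishes on $D^{1/2p}(x-\alpha_gx)D^{1/2p}$ for self-adjoint $x\in\mathcal M$: take small multiples of $D^{1/p}$ as majorants. By density, $\gamma(a-\alpha_ga)=0$ for every self-adjoint $a\in L_p(\mathcal M)$ and every $g$.

Since $L_p(\mathcal M)$ is uniformly convex, the closed convex hull of the orbit of $a$ has a unique element $a_0$ of least norm. By uniqueness, $a_0$ is fixed. Also $a-a_0$ lies in the closed convex hull of the elements $a-\alpha_ga$. Thus $\gamma(a-a_0)=0$, which is the assertion. ∎

## 7. Proof of Theorem D

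Let $\mathcal N=L_\infty(X,\mu)\,\overline\otimes\,\mathcal M$, with trace $\int\tau(\cdot)\,d\mu$. Its elements are the bounded measurable maps $X\to\mathcal M$, up to null sets.

**Proposition 3.** *Let $I$ be a countable totally ordered set. Let $(k_i,\widetilde k_i)_{i\in I}$ satisfy (K1) and (K2). Suppose also that, for all $i$ and $z$,*
$$\int k_i(z,y)\,d\mu(y)\le1,\qquad\int\widetilde k_i(z,x)\,d\mu(x)\le C .\tag{10}$$
*Then the operators $T_if(x)=\int k_i(x,y)f(y)\,d\mu(y)$ are of weak type (1,1) on $\mathcal N$, with constant $8(1+C)$.*

*Proof.* First suppose that $I$ is finite, that $f\in L_1(\mathcal N)_+$, and that $\|f(y)\|_\infty$ and $\tau(f(y))$ are bounded in $y$. Apply Lemma 2 with $b_i=T_if$. By (b), Tonelli's theorem and (c),
$$\lambda\sum_i\int\tau(h_i(x))\,d\mu(x)\le\sum_i\iint k_i(x,y)\,\tau(h_i(x)f(y))\,d\mu(x)\,d\mu(y)\le2\|f\|_1 .$$
Integrating (d) in $x$ and using (10), we obtain
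$$\mathbb E\int\tau(1-e(x,\cdot))\,d\mu(x)\le\frac{2(1+C)\|f\|_1}\lambda .$$
For a suitable $\omega$, the projection $e(\cdot,\omega)\in\mathcal N$ therefore gives the weak type inequality with constant $2(1+C)$.

In general, exhaust $I$ by finite sets. Approximate $f$ by the increasing sequence $f_N(y)=\min(f(y),N)\,\mathbf 1_{\{\tau(f(y))\le N\}}$. Each $T_i$ is a contraction on $L_1(\mathcal N)$ by (K1). Lemma 1 then applies as in Step 5 of Section 4. ∎

**Proof of Theorem D(1).** We split the radii as in [NT]. Put $r_j=(1+1/d)^j$ for $j\in\mathbb Z$. Let $L=O(d\log d)$ be the least integer with $(1+1/d)^L\ge d$. Define
$$k_j(x,y)=\frac{\mathbf 1_{B(x,r_j)}(y)}{K\mu(B(x,r_j))},\qquad\widetilde k_j(z,x)=\frac{\mathbf 1_{B(z,r_{j+1})}(x)}{K\mu(B(z,r_j))}.$$

The hypothesis gives (10) with $C=1$. It also gives $K\mu(B(x,r_j))\ge\mu(B(y,r_j))$ for $x\in B(y,r_j)$, which implies (K1).

If $i<j$ are congruent modulo $L$, then $r_i\le r_j/d$, so $r_i+r_j\le r_{j+1}$. By the triangle inequality, (K2) holds within each residue class.

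For $f\ge0$ and $r_{j-1}<r\le r_j$, we have $M_rf\le KM_{r_j}f=K^2T_jf$. Apply Proposition 3 to each residue class at level $\lambda/K^2$, and take the meet of the $L$ projections. This gives the constant $16K^2L$. ∎

**Proof of Theorem D(2).** We use cones, as in the classical proof of Besicovitch's covering theorem. By volume comparison, the unit sphere is covered by $L\le5^d$ closed balls of radius $1/2$. It is thus a union of Borel sets $S_1,\dots,S_L$ of diameter at most $1$.

Let $V_l=\{tu:t\ge0,\ u\in S_l\}$. For $u,u'\in S_l$ and $0\le s\le t$, we have $\|su-tu'\|\le s\|u-u'\|+(t-s)\le t$. Hence
$$\|v-v'\|\le\max(\|v\|,\|v'\|)\qquad(v,v'\in V_l).\tag{11}$$

Fix $l$. For rational $r>0$, define kernels on $X=\operatorname{supp}\mu$ by
$$k_r(x,y)=\frac{\mathbf 1_{B(x,r)}(y)\,\mathbf 1_{V_l}(x-y)}{\mu(B(x,r))},\qquad\widetilde k_r(z,x)=\frac{\mathbf 1_{B(z,r)}(x)}{\mu(B(z,r))}.$$
They satisfy (10) with $C=1$.

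Fix $y$ and let $W_r=\{x\in X:k_r(x,y)>0\}$. By (11), $W_r\subset B(x,r)$ for every $x\in W_r$. If $\mu(W_r)>0$, it follows that $k_r(\cdot,y)\le\mathbf 1_{W_r}/\mu(W_r)$, which gives (K1). If $\mu(W_r)=0$, then (K1) is trivial.

If $s<r$, $x\in W_s$ and $z\in W_r$, then $x\in W_r\subset B(z,r)$. This gives (K2).

Let $T_r^{(l)}$ be the corresponding operators. For $f\ge0$ we have $M_rf\le\sum_lT_r^{(l)}f$. Apply Proposition 3 for each $l$ at level $\lambda/L$, and let $e$ be the meet of the resulting projections. Then
$$\int\tau(1-e(x))\,d\mu(x)\le\frac{16L^2\|f\|_1}\lambda .$$
For almost every $x$, we have $e(x)M_rf(x)e(x)\le\lambda$ for all rational $r>0$. Since the balls are closed, $r\mapsto M_rf(x)$ is right continuous in $L_1(\mathcal M)$. The inequality therefore holds for all $r>0$. ∎
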